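\documentclass{amsart}
\usepackage{amssymb,latexsym,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\cok}{cok}
\newcommand{\cat}[1]{\mathcal{#1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\qcox}{\textnormal{Qco}(X)}

\begin{document}

\title[Failure of the telescope conjecture]{The telescope conjecture fails for projective varieties and for artin algebras}
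\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the derived category of quasi-coherent sheaves on any
smooth projective variety of dimension at least $14$, projective
space included, has a smashing subcategory which is not generated by
compact objects. The same happens for certain smooth projective
surfaces, but for no smooth curve. We also disprove the telescope
conjecture of Krause and Solberg for module categories: over every
field there is a finite dimensional commutative Gorenstein algebra
with a hereditary cotorsion pair which is not of finite type, although
both of its classes are closed under direct limits. All of the
counterexamples come from a single poset with $22$ elements, by way of
a general transfer theorem.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-introduction}

Unbounded derived categories contain very large objects, and much of
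our ability to work with them comes from building large objects out of
small ones. Gillespie's paper~\cite{gillespie} is a good illustration.
It shows that a suitable Kaplansky class, whose objects are built from
pieces of bounded size, induces a cotorsion pair and a model structure.
This gives a foundation for $\D(\qcox)$ and its tensor product when $X$
is a quasi-compact semi-separated scheme. Gillespie asks whether
$\D(\qcox)$ is a stable homotopy category in the sense of~\cite{hps},
and this was confirmed in~\cite{ajpv}.

Once the foundations are in place one wants to know when ``of bounded
size'' can be improved to ``finite''. For a compactly generated
triangulated category this is the subject of the \emph{telescope
conjecture}. It says that if a Bousfield localization preserves
coproducts, then its kernel is generated by compact objects. Krause and
Solberg formulated the corresponding statement for cotorsion pairs as
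Conjecture~7.9 of~\cite{krause-solberg}. It says that if
$(\cat{A},\cat{B})$ is a complete hereditary cotorsion pair of modules
over an artin algebra, and both classes are closed under direct limits,
then every module in $\cat{A}$ is a direct limit of finitely generated
modules in $\cat{A}$. This is known as the \emph{telescope conjecture
for module categories}.

The telescope conjecture is false for spectra~\cite{bhls}, and
Keller~\cite{keller} disproved it for the derived category of a
non-noetherian commutative ring. Under finiteness hypotheses there is a
long list of positive results. Neeman proved it for affine noetherian
schemes~\cite{neeman-chromatic}. It holds for hereditary
rings~\cite{krause-stovicek}, for $\PP^1$~\cite{krause-stevenson}, for
stable module categories of finite $p$-groups~\cite{bik}, and for
singularity categories of complete intersections~\cite{stevenson}. On
any noetherian scheme it holds for those localizations whose kernels are
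tensor ideals~\cite{ajs}; see also~\cite{antieau}. The conjecture of
Krause and Solberg was proved under a bound on projective or injective
dimension in~\cite{ast}. \v{S}aroch and
\v{S}\v{t}ov\'{\i}\v{c}ek~\cite{saroch-stovicek} proved in general that
the cotorsion pairs in question are determined by \emph{countably}
presented modules. To our knowledge the conjecture of Krause and Solberg
has remained open, and no noetherian scheme or finite dimensional algebra
was known whose derived category violates the telescope conjecture.

We show that both conjectures are false in these settings, and that in
projective geometry failure is the rule. Our main result is
Theorem~\ref{them-main}. It says that the telescope conjecture fails in
$\D(\qcox)$ for \emph{every} Cohen--Macaulay projective variety $X$ of
dimension at least $14$ over any field, and for every projective scheme
of dimension at least $14$ in characteristic zero. It also fails for some
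smooth projective variety in each dimension $d\geq 2$, and this bound on
$d$ is sharp. By~\cite{ajs} the subcategories we find cannot be tensor
ideals. So compatibility with the tensor product is an essential
hypothesis in that theorem. In Corollary~\ref{cor-krause-solberg} we
disprove the conjecture of Krause and Solberg. The algebra can be taken
to be commutative, local and self-injective. In particular the
countability bound of~\cite{saroch-stovicek} cannot be improved.

The starting point is the relation $t\sigma=\sigma t^2$ with $\sigma$
invertible. It forces $t$ to have roots of order $2^n$ for all $n$, so
one relation produces an idempotent ideal of the kind used by Keller. We
encode this relation in a finite dimensional algebra $\Lambda$. The idea
of realizing a finitely presented algebra as a localization of a finite
dimensional one is due to Neeman, Ranicki and Schofield~\cite{nrs}. The
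main problem is then to move the example into a given category, where
there is no reason to expect a full embedding of $\D(\Lambda)$. We show
that a weak kind of retraction onto $\D(\Lambda)$ is enough, and that such
a retraction can be built from a configuration of complete intersections.

The paper is organized as follows. Section~\ref{sec-preliminaries} lists
the facts we need about compactly generated categories. In
Section~\ref{sec-poset} we define $\Lambda$ and prove the transfer
theorem, Theorem~\ref{them-transfer}. Section~\ref{sec-dual} reduces its
hypothesis, for a scheme, to the vanishing of finitely many cohomology
groups. We verify this vanishing in Section~\ref{sec-sheaves}. In
Section~\ref{sec-other} we turn to stable module categories and cotorsion
pairs. Curves are treated in Appendix~\ref{appendix-curves}.

\section{Preliminaries}\label{sec-preliminaries}

We assume familiarity with triangulated categories as
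in~\cite{neeman-book} and with sheaf cohomology as in~\cite{hartshorne}.
Throughout, $k$ is an arbitrary field and $(-)^*=\Hom_k(-,k)$. Varieties
are integral. Complexes are graded cohomologically, and $\D^{\geq n}$
denotes the complexes with no cohomology in degrees less than $n$.

Let $\T$ be a compactly generated triangulated category. For a class
$\cat{S}$ of objects, $\Loc(\cat{S})$ is the smallest triangulated
subcategory which contains $\cat{S}$ and is closed under coproducts. We
write $\cat{S}^\perp$ for the class of $N$ with $\Hom(S,N[i])=0$ for all
$S\in\cat{S}$ and $i\in\Z$. A localizing subcategory $\cat{L}$ is
\emph{smashing} if its inclusion has a right adjoint and $\cat{L}^\perp$
is closed under coproducts. In this case there are functorial triangles
$$\gamma N\to N\to\lambda N\to\gamma N[1],\qquad
\gamma N\in\cat{L},\quad \lambda N\in\cat{L}^\perp ,$$
the exact functors $\gamma$ and $\lambda$ preserve coproducts, and
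$\cat{L}={}^\perp(\cat{L}^\perp)$.

\begin{definition}
The \emph{telescope conjecture holds for $\T$} if every smashing
subcategory of $\T$ is of the form $\Loc(\cat{S})$ for a set $\cat{S}$ of
compact objects of $\T$.
\end{definition}

The first three facts below can be found in~\cite{neeman-book}
and~\cite{krause-localization}.

\begin{fact}\label{fact-adjoint}
If $\cat{S}$ is a set, the inclusion of $\Loc(\cat{S})$ has a right
adjoint. So $\Loc(\cat{S})$ is smashing whenever $\cat{S}^\perp$ is closed
under coproducts.
\end{fact}

\begin{fact}\label{fact-brown}
A cohomological functor on $\T$ taking coproducts to products is
representable. An exact functor out of $\T$ which preserves products has
a left adjoint.
\end{fact}

\begin{fact}\label{fact-thick}
If $S$ is compact, then every compact object of $\T$ lying in $\Loc(S)$
is in the thick subcategory generated by $S$.
\end{fact}

The last fact follows from the universal property of the restricted
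Yoneda functor, proved in Section~2 of~\cite{krause-smashing}.

\begin{fact}\label{fact-limits}
Let $h$ be a homological functor from $\T$ to a Grothendieck category
which preserves coproducts. Let $(N_i)$ be a direct system with compatible
maps $N_i\to N$ such that $\colim\Hom(C,N_i)\cong\Hom(C,N)$ for all
compact $C$. Then $\colim h(N_i)\cong h(N)$.
\end{fact}

If $X$ is a quasi-compact separated scheme, then $\D(\qcox)$ is compactly
generated and its compact objects are the perfect
complexes~\cite{neeman-duality}. We compute $\RG=\RG(X,-)$ with the
\v{C}ech complex of a fixed finite affine cover. So it is an exact functor
on chain complexes which preserves coproducts. Tensor products of
complexes of sheaves are derived, and we compute them with the dg-flat
replacements of~\cite{gillespie}.

\section{A smashing subcategory over an incidence algebra}\label{sec-poset}

\subsection{A skew Laurent polynomial ring}

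Let $B$ be the $k$-algebra with basis the symbols $\sigma^it^\rho$, where
$i\in\Z$ and $0\leq\rho\in\Z[1/2]$, and with the commutation rule
$t^\rho\sigma=\sigma t^{2\rho}$. It is a skew Laurent polynomial ring over
the commutative domain $k[t^{1/2^\infty}]$ with respect to an automorphism.
So it is an Ore domain, and we let $Q$ be its division ring of fractions.
Sending $t^\rho$ to $0$ for all $\rho>0$ defines a homomorphism
$b\mapsto\bar b$ from $B$ to the field $K=k(\sigma)$. In the language of
Cohn~\cite{cohn}, the next lemma says that $K$ is a specialization of $Q$.

\begin{lemma}\label{lemma-rank}
Let $F'\to F\to F''$ be a complex of finitely generated free right
$B$-modules. If it is exact after applying $-\otimes_BK$, then it is exact
after applying $-\otimes_BQ$.
\end{lemma}

\begin{proof}
Let $m$ be an $r\times r$ matrix over $B$ with $\bar m$ invertible over
$K$. Any nonzero column $v\in B^r$ can be written as $v=wt^\rho$ with
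$\bar w\neq0$. Then $\bar m\bar w\neq0$, so $mv=(mw)t^\rho\neq0$. Clearing
denominators on the right, we see that $m$ is injective on $Q^r$ and hence
invertible over $Q$. Applying this to square submatrices shows that the
rank over $Q$ of any matrix over $B$ is at least its rank over $K$. Now
over either division ring the ranks of the two maps in the complex add up
to at most the rank of $F$, with equality exactly when the complex is exact.
\end{proof}

\subsection{The poset}\label{subsec-poset}

We build a two dimensional cell complex with vertices $0,1,2$. It has
eleven edges, each labeled by the element of $B$ in its subscript:
$$a_1,\,a_t,\,a_{t^2},\,a_\sigma\colon 0\to1,\qquad
b_1,\,b_t,\,b_\sigma\colon1\to2,\qquad
c_t,\,c_\sigma,\,c_{t^2},\,c_{t\sigma}\colon0\to2 .$$
We attach a triangle with edges $a_g$, $b_h$, $c_{hg}$ for each of the
eight pairs
$$(h,g)=(1,t),\ (t,1),\ (1,\sigma),\ (\sigma,1),\ (1,t^2),\ (t,t),\
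(t,\sigma),\ (\sigma,t^2).$$
Let $P$ be the set of these $22$ cells, with $p\leq q$ when $p$ is a face
of $q$. Let $J$ be the set of the $14$ vertices and edges, and put
$J(p)=\{j\in J: j\leq p\}$. Note that $p\leq q$ if and only if
$J(p)\subseteq J(q)$, and that $|J(p)|=1,3,6$ when $\dim p=0,1,2$.

Let $\Lambda$ be the incidence algebra of $P$ over $k$, with basis
$e_{pq}$ for $p\leq q$. Left $\Lambda$-modules are contravariant functors
from $P$ to vector spaces, and right modules are covariant functors. We
write $\D(\Lambda)$ for the derived category of left modules and
$\D(\Lambda^e)$ for that of bimodules. Chains in $P$ have length at most
two. So the normalized bar resolution relative to the span of the
$e_{pp}$ shows that the bimodule $\Lambda$ has projective dimension at
most two. In particular $\Lambda$ has global dimension at most two.

A left $B$-module $W$ gives a left $\Lambda$-module $\widetilde W$ as
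follows. We put $\widetilde W_p=W$ for all $p$. For $p\leq q$ the map
$\widetilde W_q\to\widetilde W_p$ is the identity if $p$ and $q$ have the
same first vertex. Otherwise it is multiplication by the label of the edge
of $q$ which joins the two first vertices.

Conversely, let $N$ be a left $\Lambda$-module for which $N_q\to N_p$ is
invertible whenever $p\leq q$ have the same first vertex. Then each edge
$i\to j$ induces a linear map $N_i\to N_j$, which we call by the same name,
and each triangle gives an equation $b_ha_g=c_{hg}$. We call $N$
\emph{regular} if, in addition, $a_1$, $b_1$ and $a_\sigma$ are invertible.
In this case use $a_1$ and $b_1$ to identify $N_0$, $N_1$ and $N_2$, and put
$t=a_t$ and $\sigma=a_\sigma$. The eight triangles give $b_t=t$,
$b_\sigma=\sigma$, $a_{t^2}=t^2$ and $t\sigma=\sigma t^2$. Therefore the
operators $t_n=\sigma^nt\sigma^{-n}$ on $N_0$ satisfy
$$t_0=t,\qquad t_{n+1}^2=t_n .$$
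They are natural in $N$. Each $\widetilde W$ is regular, and its operator
$t$ is the given action of $t\in B$.

\begin{proposition}\label{prop-smashing}
Let $\cat{Y}\subseteq\D(\Lambda)$ be the class of complexes all of whose
cohomology modules are regular with $t=0$. Then $\cat{Y}$ is closed under
coproducts, and $\cat{Y}=\cat{S}^\perp$ for a set $\cat{S}$. Furthermore
$\widetilde K\in\cat{Y}$ and $\widetilde Q\notin\cat{Y}$.
\end{proposition}

\begin{proof}
Only the existence of $\cat{S}$ needs proof. A module is regular when
certain of its structure maps are invertible, and these maps are represented
by maps between indecomposable projectives. Let $\cat{S}_0$ be the set of
their cones. Then $\cat{S}_0^\perp$ consists of the complexes with regular
cohomology. Let $R\in\cat{S}_0^\perp$ be the localization of $\Lambda e_{00}$
given by Fact~\ref{fact-adjoint}. For $N\in\cat{S}_0^\perp$ we have
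$\Hom(R,N)=H^0(N)_0$. By the Yoneda lemma each $t_n$ is induced by an
endomorphism of $R$. Let $R_\infty$ be the homotopy colimit of
$$R\xrightarrow{t_1}R\xrightarrow{t_2}R\xrightarrow{t_3}\cdots .$$
For $N\in\cat{S}_0^\perp$ there are exact sequences
$$0\to{\lim}^1H^{i-1}(N)_0\to\Hom(R_\infty,N[i])\to\lim H^i(N)_0\to0 ,$$
where the towers have transition maps $t_1,t_2,\dots$. If $N\in\cat{Y}$
then these maps are zero, so $N\in R_\infty^\perp$. Conversely suppose
$N\in R_\infty^\perp$ and let $x\in H^i(N)_0$. The sequence
$(t_nx)_{n\geq0}$ lies in the inverse limit because
$t_{n+1}(t_{n+1}x)=t_nx$. So it is zero, and $tx=0$. Thus
$\cat{S}=\cat{S}_0\cup\{R_\infty\}$ works.
\end{proof}

The next proposition says that finite data cannot separate $\widetilde Q$
from $\widetilde K$ in this way.

\begin{proposition}\label{prop-specialization}
Let $\varphi$ be a $k$-linear homological functor from $\D(\Lambda)$ to
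vector spaces which preserves coproducts. Suppose $\varphi(\Lambda[i])$ is
finite dimensional for each $i$. If $\varphi(\widetilde K)=0$, then
$\varphi(\widetilde Q)=0$.
\end{proposition}

\begin{proof}
By Fact~\ref{fact-brown} the functor $\varphi(-)^*$ is represented by a
complex. Its cohomology is finite dimensional in each degree, so it is
isomorphic to $Y^*$ for a complex $Y$ of right modules with the same
property. Thus $\varphi(N)^*\cong H^0(Y\otimes^L_\Lambda N)^*$. A module $N$
has flat dimension at most two, so the right side does not change when $Y$ is
replaced by $\tau_{\geq-1}\tau_{\leq3}Y$. We may therefore assume that $Y$ is a
bounded complex of finitely generated projectives. Then
$F=Y\otimes_\Lambda\widetilde B$ is a complex of finitely generated free right
$B$-modules, and $Y\otimes_\Lambda\widetilde W=F\otimes_BW$ for every $W$. Now
apply Lemma~\ref{lemma-rank}.
\end{proof}

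\subsection{The transfer theorem}

\begin{theorem}\label{them-transfer}
Let $\T$ be a compactly generated $k$-linear triangulated category. Suppose
there are $k$-linear exact functors $H\colon\D(\Lambda)\to\T$ and
$U\colon\T\to\D(\Lambda)$ which satisfy the following:

(1) $H$ preserves coproducts.

(2) $U$ preserves products and coproducts.

(3) $UH\cong V\otimes_k-$, where $V$ is a nonzero graded vector space which
is finite dimensional in each degree.

Then the telescope conjecture fails for $\T$. In particular it fails for
$\D(\Lambda)$.
\end{theorem}

\begin{proof}
By Fact~\ref{fact-brown}, $U$ has a left adjoint $G$. The object $G\Lambda$ is
compact because $U$ preserves coproducts. Take $\cat{S}$ as in
Proposition~\ref{prop-smashing} and put $\cat{L}=\Loc(G\cat{S})$. By adjunction
$\cat{L}^\perp=U^{-1}(\cat{Y})$. This class is closed under coproducts, so
$\cat{L}$ is smashing. By (3) we have $H\widetilde K\in\cat{L}^\perp$ and
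$H\widetilde Q\notin\cat{L}^\perp$.

Let $C\in\cat{L}$ be compact in $\T$. Since
$\cat{L}\subseteq\Loc(G\Lambda)$, Fact~\ref{fact-thick} puts $C$ in the thick
subcategory generated by $G\Lambda$. The spaces
$\Hom(G\Lambda,H\Lambda[i])\cong V^i\otimes_k\Lambda$ are finite dimensional, and
hence so are the spaces $\Hom(C,H\Lambda[i])$. Therefore
Proposition~\ref{prop-specialization} applies to $\varphi=\Hom(C,H(-))$, and it
gives $\Hom(C,H\widetilde Q)=0$. If $\cat{L}$ were generated by compact objects,
this would force $H\widetilde Q\in\cat{L}^\perp$.
\end{proof}

By~\cite{krause-stovicek}, no ring of global dimension less than two could take
the place of $\Lambda$.

\section{Dual complexes}\label{sec-dual}

In this section $X$ is a quasi-compact separated $k$-scheme. Let $M$ be a bounded
complex of vector bundles on $X$ with a left action of $\Lambda$. It gives a functor
$$U\colon\D(\qcox)\to\D(\Lambda),\qquad UZ=\RG(M\otimes Z),$$
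with left adjoint $GN=M^\vee\otimes^L_\Lambda N$. Both functors preserve coproducts.
The same formulas define an adjunction between complexes of sheaves with a right
$\Lambda$-action and $\D(\Lambda^e)$, which is compatible with forgetting the right
action. We call a complex $Z$ of quasi-coherent sheaves with a right $\Lambda$-action
\emph{dual to $M$} if $UZ\cong V\otimes_k\Lambda^*$ in $\D(\Lambda^e)$ for a nonzero
finite dimensional vector space $V$. No finiteness is asked of $Z$.

\begin{lemma}\label{lemma-dual suffices}
If some such $M$ has a dual complex, then the telescope conjecture fails for
$\D(\qcox)$.
\end{lemma}

\begin{proof}
Since $\Lambda$ has finite global dimension, $\Lambda^*\otimes^L_\Lambda-$ is an
autoequivalence of $\D(\Lambda)$ with inverse $\RHom_\Lambda(\Lambda^*,-)$. Put
$HN=Z\otimes^L_\Lambda\RHom_\Lambda(\Lambda^*,N)$. Then
$UHN\cong UZ\otimes_\Lambda^L\RHom_\Lambda(\Lambda^*,N)\cong V\otimes_kN$, and
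Theorem~\ref{them-transfer} applies.
\end{proof}

\subsection{Killing higher cohomology}

We now show that it is enough to find a complex which is dual to $M$ in low degrees.
The proof adapts a construction of Rickard~\cite{rickard} to bimodules. In this lemma
$\Lambda$ may be replaced by any finite dimensional algebra, and we will also use it
for the algebra $k$.

\begin{lemma}\label{lemma-killing}
Let $m\geq1$, and suppose the bimodule $\Lambda$ has projective dimension at most $m$.
Assume the following:

(1) For all simple left modules $S$ and $S'$, the map
$\Hom(S',S[i])\to\Hom(GS',GS[i])$ is bijective for $i\leq0$ and injective for $i=1$.

(2) There is a complex $Z_0$ with a right $\Lambda$-action such that
$\tau_{<m}UZ_0\cong\Lambda^*$ in $\D(\Lambda^e)$.

Then there are triangles $GN_n\to Z_n\to Z_{n+1}\to GN_n[1]$, with
$N_n\in\D^{\geq m}(\Lambda^e)$, such that the homotopy colimit $Z$ of the $Z_n$
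satisfies $UZ\cong\Lambda^*$.
\end{lemma}

\begin{proof}
We first claim that the cone of the unit $N\to UGN$ is in $\D^{\geq1}$ whenever
$N\in\D^{\geq0}$. If $N$ is simple and $C$ is this cone, then (1) gives
$\Hom(S',C[i])=0$ for all $i\leq0$ and all simple $S'$. The same then holds with
$\Lambda$ in place of $S'$, which is the claim. Every module has a finite filtration by
coproducts of simple modules. So the claim follows for modules, and then for bounded
complexes in $\D^{\geq0}$. A general $N$ is the homotopy colimit of its truncations
$\tau_{\leq n}N$, and $UG$ preserves coproducts. This proves the claim.

Suppose we have $Z_n$ with $\tau_{<m}UZ_n\cong\Lambda^*$, and put
$N_n=\tau_{\geq m}UZ_n$. The bimodule $\Lambda^*$ has injective dimension at most $m$,
so $\Hom(N_n,\Lambda^*[1])=0$ in $\D(\Lambda^e)$. Hence $UZ_n\to N_n$ has a section. Let
$GN_n\to Z_n$ be adjoint to this section and let $Z_{n+1}$ be its cone.

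By the claim, $H^i(N_n)\to H^i(UGN_n)$ is bijective for $i\leq m$. Also the section
factors through $UGN_n$. So the map $H^i(UGN_n)\to H^i(UZ_n)$ has zero source for $i<m$,
is bijective for $i=m$, and is surjective for $i>m$. By the long exact sequence,
$H^i(UZ_n)\to H^i(UZ_{n+1})$ is bijective for $i<m$ and zero for $i\geq m$. Thus the
induction continues, and $H^i(UZ)=\colim H^i(UZ_n)$ is $\Lambda^*$ for $i=0$ and zero
otherwise.
\end{proof}

\subsection{Cellular complexes}

For $q,s\in P$ we put $\delta(q,s)=\dim q-\dim s$, and we write $\delta$ when the pair
is clear. The construction in the next proof is modeled on Verdier duality for cellular
sheaves; see~\cite{curry}. All diagrams of complexes commute strictly.

\begin{proposition}\label{prop-cellular}
Let $(E_p)$ be a covariant $P$-diagram of bounded complexes of vector bundles on $X$,
and let $(F_p)$ be a contravariant $P$-diagram of complexes of quasi-coherent sheaves.
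Assume the following:

(a) $\Hom(E_q,E_s[i])=0$ for $i\leq\delta(q,s)$, except that $\Hom(E_q,E_q)=k$. If $q<s$
and $\delta(q,s)=-1$, then $E_q\to E_s$ is nonzero in $\D(\qcox)$.

(b) If $q\not\leq s$, then $\RG(E_s\otimes F_q)\in\D^{\geq2+\delta(q,s)}$.

(c) In the derived category of diagrams on
$\{(q,s):q\leq s\}\subseteq P^{\mathrm{op}}\times P$, there is a morphism from the constant
diagram $k$ to $(q,s)\mapsto\RG(E_s\otimes F_q)$ whose cone at $(q,s)$ is in
$\D^{\geq2+\delta(q,s)}$.

For a right $\Lambda$-module $W$ let
$$\CC(W)=\bigoplus_{s\in P}W_s\otimes_kE_s[-\dim s]$$
be the total complex of the cellular cochain complex of the diagram
$s\mapsto W_s\otimes_kE_s$, formed with the usual incidence signs. Put $M=\CC(\Lambda^*)$,
with its remaining left action. Then there is a complex $Z$ with $UZ\cong\Lambda^*$ in
$\D(\Lambda^e)$.
\end{proposition}

\begin{proof}
We check the two hypotheses of Lemma~\ref{lemma-killing} with $m=2$.

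For a finite dimensional left module $N$ we have $GN=\CC(N^*)^\vee$. So (1) is equivalent
to the same statement for the functor $\CC$ and the simple right modules $S_q$. Now
$\CC(S_q)=E_q[-\dim q]$, so
$$\Hom(\CC(S_q),\CC(S_s)[i])=\Hom(E_q,E_s[i+\delta]).$$
The group $\Ext^1(S_q,S_s)$ is zero unless $q<s$ and $\delta=-1$. In that case it is one
dimensional, and $\CC$ takes a generator to the structure map $E_q\to E_s$. Thus (1)
follows from (a).

For (2), let
$$\Theta_p=\bigoplus_{q\geq p}F_q[\dim q]$$
be the quotient of the total cellular chain complex of $(F_q)$ by the subcomplex of terms
with $q\not\geq p$. For $p\leq p'$ we have projections $\Theta_p\to\Theta_{p'}$, so
$\Theta=\bigoplus_p\Theta_p$ has a right $\Lambda$-action. We will show that
$\tau_{<2}\RG(\CC(W)\otimes\Theta)\cong W$ as right modules, naturally in $W$. Taking
$W=\Lambda^*$ then gives (2) with $Z_0=\Theta$.

The complex $\RG(\CC(W)\otimes\Theta_p)$ is a total complex with terms
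$$W_s\otimes_k\RG(E_s\otimes F_q)[\delta(q,s)],\qquad s\in P,\quad q\geq p .$$
Its cellular differentials raise $s$ or lower $q$. So the terms with $q\leq s$ form a
subcomplex, and by (b) the quotient is in $\D^{\geq2}$. By (c) this subcomplex receives a
map, with cone in $\D^{\geq2}$, from the complex of vector spaces
$$L_p=\bigoplus_{p\leq q\leq s}W_s[\delta(q,s)] .$$
All of this is natural in $p$ and $W$, so it remains to compute the cohomology of $L$.

Filter $L_p$ by $\dim s$. The piece belonging to $s$ is a shift of $W_s$ tensored with the
chain complex on the cells $q$ with $p\leq q\leq s$. Since $s$ is a simplex, this is acyclic
unless $s=p$. So $L_p$ has cohomology only in degree zero, and projection to the term
$q=s=p$ identifies $H^0(L_p)$ with $W_p$. A cocycle of degree zero is a family
$(w_q\in W_q)_{q\geq p}$. If $p$ is a face of $p'$ of codimension one, the cocycle equation
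at $(q,s)=(p,p')$ says that $w_{p'}$ is the image of $w_p$ up to sign. The incidence number
of $p$ and $p'$ occurs on both sides of this equation, so the sign depends only on $\dim p$.
After rescaling by signs, the identifications therefore give a natural isomorphism of right
modules $H^0(L)\cong W$.
\end{proof}

\section{Chain complexes of quasi-coherent sheaves}\label{sec-sheaves}

We give two constructions of diagrams satisfying Proposition~\ref{prop-cellular}. The first
works on any sufficiently large variety, and the second on special varieties of small dimension.

\subsection{Configurations of complete intersections}

\begin{proposition}\label{prop-large}
Let $X$ be a projective $k$-scheme with a very ample line bundle $\OO(1)$. Suppose
$g\colon X'\to X$ is a morphism from a Cohen--Macaulay projective variety such that
$H^i(X',g^*\OO(-n))=0$ for all $i<14$ and $n\geq1$. Then the telescope conjecture fails for
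$\D(\qcox)$.
\end{proposition}

\begin{proof}
For each $j\in J$ we choose two sections of positive powers of $\OO(1)$. By homogeneous prime
avoidance we can choose these $28$ sections one at a time so that any $r$ of them cut out a
subset of $X'$ which is empty or has codimension $r$. Since $X'$ is Cohen--Macaulay, any of them
which vanish at a point of $X'$ form a regular sequence there.

Let $\Phi(p)$ be the set of the $2|J(p)|$ sections attached to the elements of $J(p)$. Let $E_p$
be the Koszul complex on $\Phi(p)$, placed in degrees $\leq0$. The inclusions $E_p\to E_q$ for
$p\leq q$ form a covariant diagram on $X$, and we let $M=\CC(\Lambda^*)$.

Put $k'=H^0(X',\OO_{X'})$, a finite field extension of $k$. It is enough to find $Z'$ on $X'$ with
$\RG(X',g^*M\otimes Z')\cong k'\otimes_k\Lambda^*$. Indeed $Rg_*Z'$ is then dual to $M$ by the
projection formula, and Lemma~\ref{lemma-dual suffices} applies. We will get $Z'$ from
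Proposition~\ref{prop-cellular}, applied over $k'$ to the diagram $(g^*E_p)$. So from now on we work
on $X'$, we write $\OO=\OO_{X'}$, we drop $g^*$, and we write $k$ for $k'$.

Let $\cat{I}_p$ be the ideal sheaf generated by $\Phi(p)$ and let $\OO_p=\OO/\cat{I}_p$. Then $E_p$
is a resolution of $\OO_p$. Since $|\Phi(p)|\leq12$, the sheaf $\cat{I}_p$ has a resolution of length
at most $11$ by sums of line bundles $\OO(-n)$ with $n\geq1$. Therefore
\begin{equation}\label{eq-lefschetz}
\RG(\cat{I}_p)\in\D^{\geq3}.
\end{equation}
In particular $H^0(\OO_p)=k$. Next, if $q\not\leq s$ then $J(q)\setminus J(s)$ is nonempty, and it has
at least $2\delta(q,s)$ elements. Hence
\begin{equation}\label{eq-count}
c(q,s):=|\Phi(q)\setminus\Phi(s)|\geq2+\delta(q,s)\qquad\text{when } q\not\leq s .
\end{equation}

\emph{Step 1: Condition (a).} We have $\Hom(E_q,E_s[i])=H^i\RG(E_q^\vee\otimes\OO_s)$. Write
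$E_q^\vee$ as the tensor product of the dual Koszul complexes on $\Phi(q)\setminus\Phi(s)$ and on
$\Phi(q)\cap\Phi(s)$. By regularity, the first factor tensored with $\OO_s$ has cohomology only in degree
$c(q,s)$. The second factor is a bounded complex of flat sheaves in degrees $\geq0$. So
$E_q^\vee\otimes\OO_s\in\D^{\geq c(q,s)}$. When $q\not\leq s$ the required vanishing follows
from~\eqref{eq-count}. When $q\leq s$ we have $\delta\leq0$, with equality only if $q=s$. In this case the
groups vanish for $i<0$, and for $i=0$ we get $H^0(\OO_s)=k$, spanned by the structure map. This proves (a).

\emph{Step 2: The diagram $F$.} Apply Lemma~\ref{lemma-killing} to the algebra $k$, with $m=1$ and with
$\OO$ in the roles of both $M$ and $Z_0$. We obtain a complex $\Omega$ with $\RG(\Omega)\cong k$, which we
may take to be dg-flat. It is the homotopy colimit of a sequence which starts with $\OO$ and whose cones are
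coproducts of objects $\OO[-i]$ with $i\geq0$. Consequently, for any complex $\cat{E}$ and any $n$,
\begin{equation}\label{eq-omega}
\RG(\cat{E})\in\D^{\geq n}\quad\Longrightarrow\quad\RG(\cat{E}\otimes\Omega)\in\D^{\geq n}.
\end{equation}
For a section $f$, let $\iota_f$ be the inclusion of the open set where $f$ does not vanish. Let
$\check K_f$ be the complex of flat sheaves $\OO\to\iota_{f*}\iota_f^*\OO$ in degrees $0$ and $1$. We define
$$\check K_q=\bigotimes_{f\in\Phi(q)}\check K_f,\qquad F_q=\check K_q\otimes\Omega .$$
The projections $\check K_f\to\OO$ make these into contravariant diagrams.

\emph{Step 3: Condition (b).} The complex $\check K$ on a regular sequence of length $c$ has cohomology
only in degree $c$. So the argument of Step~1 shows that $\OO_s\otimes\check K_q\in\D^{\geq c(q,s)}$. Now (b)
follows from~\eqref{eq-count} and~\eqref{eq-omega}.

\emph{Step 4: Condition (c).} Let $q\leq s$. Every $f\in\Phi(q)$ annihilates $\OO_s$, so
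$\OO_s\otimes\check K_q=\OO_s$. We get maps of diagrams
$$\RG(E_s\otimes F_q)\xrightarrow{\ \simeq\ }\RG(\OO_s\otimes\Omega)\longleftarrow\RG(\Omega)\simeq k .$$
The cone of the second map is $\RG(\cat{I}_s\otimes\Omega)[1]$. This is in $\D^{\geq2}$ by~\eqref{eq-lefschetz}
and~\eqref{eq-omega}. Since $\delta\leq0$, condition (c) holds.
\end{proof}

\subsection{Varieties of small dimension}

\begin{proposition}\label{prop-small}
For $2\leq d\leq30$ there is a smooth projective variety $X$ of dimension $d$ over $k$ such that the telescope
conjecture fails for $\D(\qcox)$.
\end{proposition}

\begin{proof}
Let $S$ be the blowup of $\PP^2$ at a rational point, with exceptional curve $e$. Put $\cat{L}_0=\OO_S$ and
$\cat{L}_1=\OO_S(e)$, with the canonical map $\cat{L}_0\to\cat{L}_1$. Then $\RHom(\cat{L}_i,\cat{L}_j)=k$ for
$i\leq j$, and $\RHom(\cat{L}_1,\cat{L}_0)=0$.

On $\PP^1$ let $\cat{N}$ be the complex $\OO(-1)^2\to\OO$ in degrees $-1$ and $0$ given by the coordinates. It is
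quasi-isomorphic to $\OO(-2)[1]$, and the inclusion $\OO\to\cat{N}$ spans $\RG(\cat{N})=k$. On $\PP^1\times\PP^1$ we
obtain chain maps
$$\cat{N}_0=\OO\boxtimes\OO\ \longrightarrow\ \cat{N}_1=\cat{N}\boxtimes\OO\ \longrightarrow\
\cat{N}_2=\cat{N}\boxtimes\cat{N}.$$
Let $\chi_p\colon J\to\{0,1\}$ be the characteristic function of $J(p)$. On the $30$ dimensional variety
$Y=S^J\times\PP^1\times\PP^1$ define a covariant diagram by
$$E_p=\Bigl(\boxtimes_{j\in J}\,\cat{L}_{\chi_p(j)}\Bigr)\boxtimes\cat{N}_{\dim p},$$
and put $F_p=E_p^\vee$. By the K\"unneth formula $\RG(Y,E_s\otimes F_q)=\RHom(E_q,E_s)$ is zero if $q\not\leq s$.
If $q\leq s$ it is $k$ in degree zero, spanned by the structure map. So on the pairs $q\leq s$ it is isomorphic to
the constant diagram $k$.

Each $E_s\otimes F_q$ is quasi-isomorphic to $\cat{M}_{qs}[-\delta(q,s)]$ for a line bundle $\cat{M}_{qs}$. Let
$X\subseteq Y$ be a smooth complete intersection of $30-d$ hypersurface sections of large degree. It exists by
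Bertini's theorem, or by~\cite{poonen} if $k$ is finite. Serre duality and Serre vanishing, applied to the Koszul
resolution of $\cat{I}_X$, give $\RG(Y,\cat{I}_X\otimes\cat{M}_{qs})\in\D^{\geq3}$ for all $q$ and $s$. Hence the cone of
$$\RG(Y,E_s\otimes F_q)\to\RG(X,(E_s\otimes F_q)|_X)$$
is in $\D^{\geq2+\delta}$. In particular this map is bijective on cohomology in degrees $\leq1+\delta$. Conditions (a),
(b) and (c) for the restricted diagrams now follow from the computation on $Y$. Also $H^0(X,\OO_X)=k$, so $X$ is
connected. We conclude by Proposition~\ref{prop-cellular} and Lemma~\ref{lemma-dual suffices}.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{them-main}
Let $k$ be any field.

(1) Let $X$ be a projective $k$-scheme of dimension at least $14$. Assume that $X$ is a Cohen--Macaulay variety or that
$k$ has characteristic zero. Then $\D(\qcox)$ has a smashing subcategory which is not generated by perfect complexes. In
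particular this holds for $\PP^n_k$ when $n\geq14$.

(2) There is a smooth projective variety $X$ of dimension $d$ over $k$ for which $\D(\qcox)$ has such a subcategory if and
only if $d\geq2$.
\end{theorem}

\begin{proof}
For (1) we use Proposition~\ref{prop-large}. If $X$ is a Cohen--Macaulay variety, take $X'=X$. By Serre duality and Serre
vanishing, $H^i(X,\OO(-n))=0$ for $i<\dim X$ and $n\gg0$, so the hypothesis holds after replacing $\OO(1)$ by a power. In
characteristic zero, let $X'$ be a projective resolution of singularities of a reduced irreducible component of $X$ of maximal
dimension. Then $g^*\OO(1)$ is nef and big, and the hypothesis is the Kawamata--Viehweg vanishing theorem
(Theorem~4.3.1 of~\cite{lazarsfeld}).

In (2), existence for $d\geq2$ follows from (1) and Proposition~\ref{prop-small}. The case $d\leq1$ is
Proposition~\ref{prop-curves}.
\end{proof}

The number $14$ comes from the size of our configuration, and we have not tried to make it optimal. We do not know whether the
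telescope conjecture holds for $\PP^2$. More generally, does it hold for any smooth projective variety of dimension at least two?

\section{Other applications}\label{sec-other}

We now apply Theorem~\ref{them-transfer} to stable module categories. Let $A$ be a finite dimensional self-injective algebra. Its
stable category $\mathrm{StMod}(A)$ is compactly generated, and the compact objects are the finitely generated modules, up to
isomorphism. It is equivalent to the homotopy category of acyclic complexes of projective $A$-modules, where products and coproducts
are formed degreewise.

\begin{lemma}\label{lemma-commutative}
There is a finite dimensional commutative local $k$-algebra $R$, a contravariant $P$-diagram $(M_p)$ of finitely generated $R$-modules,
and a covariant $P$-diagram $(Z_p)$ of complexes of free $R$-modules, such that $M\otimes_RZ\cong\Lambda$ in $\D(\Lambda^e)$. Here
$M=\bigoplus M_p$ and $Z=\bigoplus Z_p$.
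\end{lemma}

\begin{proof}
We first solve the same problem for the poset $0<1$, over the ring $R_0=k[x,y,z]/(x,y,z)^2$. Let $M^1$ have basis $e,f,e',f'$, with
$$ye=e',\qquad ze=f',\qquad xf=f',$$
and with all other products of a variable and a basis element equal to zero. Let $M^0$ be the quotient of $M^1$ by the span of $f$ and $f'$.

Let $N'$ and $N''$ be $\Z$-graded vector spaces of countably infinite dimension in each degree. We can choose operators $\xi,\eta,\zeta$ of
degree one on $N=N'\oplus N''$ as follows. Both $\xi$ and $\eta$ preserve the two summands. On $N'$ the map $\eta$ is bijective, and $\xi$ is
injective with cokernel $k$ in degree one. On $N''$ the map $\xi$ is bijective, and $\eta$ is surjective with kernel $k$ in degree zero. Finally
$\zeta N'=0$, $\zeta N''\subseteq N'$, and $\zeta$ induces an isomorphism $\ker\eta\to\cok\xi$.

Put $Z^0=R_0\otimes_kN$ with differential $x\xi+y\eta+z\zeta$. This squares to zero because $(x,y,z)^2=0$. Let $Z^1=R_0\otimes_kN/N'$ be the
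quotient complex. (Superscripts on $M$ and $Z$ are labels, not degrees.) The differential of $M^1\otimes_{R_0}Z^0$ is
$$e\otimes u+f\otimes v\ \longmapsto\ e'\otimes\eta u+f'\otimes(\zeta u+\xi v).$$
By our choices this is a bijection onto $e'\otimes N\oplus f'\otimes N$, so the complex is acyclic. On $N/N'$ we have $\zeta=0$ and $\xi$ is
bijective. So each of the other three complexes $M^i\otimes_{R_0}Z^j$, with $i\leq j$, has cohomology $e\otimes\ker\eta=k$ in degree zero. The
quotient maps $M^1\to M^0$ and $Z^0\to Z^1$ identify these three copies of $k$.

Now let $R=\bigotimes_{j\in J}R_0$, and with $\chi_p$ as in Proposition~\ref{prop-small} put
$$M_p=\bigotimes_{j\in J}M^{\chi_p(j)},\qquad Z_p=\bigotimes_{j\in J}Z^{\chi_p(j)} ,$$
all tensor products being over $k$. By the K\"unneth formula $M_p\otimes_RZ_q$ is acyclic unless $J(p)\subseteq J(q)$, that is, unless $p\leq q$.
In that case its cohomology is $k$ in degree zero, compatibly with the structure maps. This is the bimodule $\Lambda$.
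\end{proof}

\begin{theorem}\label{them-stable}
Over any field $k$ there is a finite dimensional commutative local Gorenstein algebra $A$ such that the telescope conjecture fails for
$\mathrm{StMod}(A)$.
\end{theorem}

\begin{proof}
Take $R$, $M$ and $Z$ from Lemma~\ref{lemma-commutative}. Let $R'=R\ltimes R^*$ be the trivial extension, let $k[\epsilon]$ be the dual numbers, and
put $A=k[\epsilon]\otimes_kR'$. This is a commutative local Frobenius algebra. We view $M$ as an $A$-module through the projection $A\to R$. Let $\T$
be the homotopy category of acyclic complexes of projective $A$-modules, and define
$$U\colon\T\to\D(\Lambda),\qquad UI=M\otimes_AI .$$
This functor is exact and preserves coproducts. It preserves products because $M$ is finitely presented.

Let $T$ be the acyclic complex $\cdots\xrightarrow{\epsilon}k[\epsilon]\xrightarrow{\epsilon}k[\epsilon]\xrightarrow{\epsilon}\cdots$. For
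$N\in\D(\Lambda)$ let $\mathbf{p}N$ be a dg-projective resolution, and put
$$HN=T\otimes_k\bigl(R'\otimes_RZ\otimes_\Lambda\mathbf{p}N\bigr).$$
This is a complex of projective $A$-modules, and it is acyclic because $T$ is acyclic and $k$ is a field. So $H\colon\D(\Lambda)\to\T$ is an exact
functor which preserves coproducts. Finally
$$UHN\cong(k\otimes_{k[\epsilon]}T)\otimes_k(M\otimes_RZ)\otimes_\Lambda\mathbf{p}N\cong V\otimes_kN,$$
where $V$ is one dimensional in every degree. So Theorem~\ref{them-transfer} applies.
\end{proof}

Recall that a cotorsion pair $(\cat{A},\cat{B})$ over an artin algebra is of \emph{finite type} if $\cat{B}$ is the right $\Ext^1$-orthogonal of the
finitely generated modules in $\cat{A}$.

\begin{corollary}\label{cor-krause-solberg}
Over the algebra $A$ of Theorem~\ref{them-stable} there is a complete hereditary cotorsion pair $(\cat{A},\cat{B})$, with both classes closed under direct
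limits, which is not of finite type. Furthermore some module in $\cat{A}$ is not a direct limit of finitely generated modules in $\cat{A}$. Thus the telescope
conjecture for module categories is false.
\end{corollary}

\begin{proof}
We recall the translation, which is due to Krause and Solberg~\cite{krause-solberg}. Let $\cat{L}$ be any smashing subcategory of $\mathrm{StMod}(A)$, and let
$\cat{A}$ and $\cat{B}$ be the classes of modules lying in $\cat{L}$ and $\cat{L}^\perp$. Since $\Ext^i_A(N,N')=\underline{\Hom}(N,N'[i])$ for $i\geq1$, these form
a hereditary cotorsion pair. It is complete because the triangles $\gamma N\to N\to\lambda N$ and their rotations are realized by short exact sequences.

The class $\cat{A}$ is the common kernel of the functors $\underline{\Hom}(C,\lambda(-))$ with $C$ finitely generated. Likewise $\cat{B}$ is the common kernel of the
functors $\underline{\Hom}(C,\gamma(-))$. Since $\underline{\Hom}(C,-)$ commutes with direct limits of modules, Fact~\ref{fact-limits} shows that both classes are
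closed under direct limits.

Now choose $\cat{L}$ not generated by compact objects. The finitely generated modules in $\cat{A}$ generate a smashing subcategory $\cat{L}'\subsetneq\cat{L}$, with
cotorsion pair $(\cat{A}',\cat{B}')$. Their right $\Ext^1$-orthogonal is $\cat{B}'\neq\cat{B}$. By the last paragraph, their direct limits all lie in
$\cat{A}'\neq\cat{A}$.
\end{proof}

\appendix

\section{Curves}\label{appendix-curves}

The result below is the analog for curves of the theorem of Krause and \v{S}\v{t}ov\'{\i}\v{c}ek on hereditary rings~\cite{krause-stovicek}. We need it only for the
sharpness in Theorem~\ref{them-main}(2), and we include a proof for completeness.

\begin{proposition}\label{prop-curves}
If $X$ is a smooth projective variety of dimension at most one, then the telescope conjecture holds for $\D(\qcox)$.
\end{proposition}

\begin{proof}
The category $\qcox$ is hereditary, so every complex is the coproduct of its shifted cohomology sheaves. Coherent sheaves are compact. Let $\cat{L}$ be smashing. Both
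$\cat{L}$ and $\cat{L}^\perp$ contain the cohomology sheaves of their objects. Let $\cat{Y}$ be the class of sheaves in $\cat{L}^\perp$. For a coherent sheaf $F$ let $rF$
be the kernel of $F\to H^0(\lambda F)$. Any map from $F$ to an object of $\cat{Y}$ factors through $\lambda F$, and so vanishes on $rF$.

We claim that every map $u\colon rF\to Y$ with $Y\in\cat{Y}$ is zero. Pushing out along $u$ gives an extension of $F/rF$ by $Y$. Since $F/rF\subseteq H^0(\lambda F)$ and
$\Ext^2=0$, this extension embeds in an extension $Y'$ of $H^0(\lambda F)$ by $Y$. But $Y'\in\cat{Y}$, so $F\to Y'$ vanishes on $rF$. Thus $u=0$.

Now let $N$ be a sheaf in $\cat{L}$ and let $F\subseteq N$ be coherent. For $Y\in\cat{Y}$ the group $\Ext^1(rF,Y)$ is a quotient of $\Ext^1(N,Y)=0$. Together with the claim
this shows $rF\in\cat{L}$. By Fact~\ref{fact-limits} we have $\colim_FH^0(\lambda F)=H^0(\lambda N)=0$, so $N$ is the union of the sheaves $rF$. Hence every nonzero object
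of $\cat{L}$ receives a nonzero map from a compact object in $\cat{L}$. If $\cat{L}'$ is generated by these compact objects, then $\cat{L}\cap\cat{L}'^\perp=0$, and
Fact~\ref{fact-adjoint} gives $\cat{L}=\cat{L}'$.
\end{proof}

\end{document}
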